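# The constant in the even cycle theorem is at most √k/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every fixed $k\ge 4$,
$$\mathrm{ex}(n,C_{2k})\le\left(\tfrac12(k-1)^{\frac{k-1}{2k}}+o(1)\right)n^{1+1/k}.$$
This removes the logarithmic factor from the bounds of Bukh–Jiang and He, and it improves the best known leading constant for every $k\ge4$. We also prove a bipartite version, which is attained by blow-ups of generalized hexagons and octagons. In particular, the maximum number of edges in a $C_{10}$-free bipartite graph with classes of sizes $n$ and $4n$ is $(4+o(1))n^{6/5}$. The starting point is the $A$–$B$ path lemma of Gao, Huo and Ma.

## 1. Introduction

Let $\mathrm{ex}(n,C_{2k})$ be the maximum number of edges in an $n$-vertex graph with no cycle of length $2k$. Let $\mathrm{ex}(m,n,C_{2k})$ be the corresponding maximum over bipartite graphs with classes of sizes $m$ and $n$.

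### Previous results

Bondy and Simonovits [2] proved that $\mathrm{ex}(n,C_{2k})\le(c_k+o(1))n^{1+1/k}$ for some constant $c_k$. The successive values of this constant are as follows.

| Source | $c_k$ |
|---|---|
| Bondy and Simonovits [2] | $20k$ |
| Verstraëte [13] | $8(k-1)$ |
| Pikhurko [11] | $k-1$ |
| Bukh and Jiang [3] | $80\sqrt k\,\log k$ |
| He [7] | $16\sqrt{5k\log k}$ |

For $k\ge 4$, the best known constant has been the smaller of Pikhurko's and He's; see [14] for a recent account. He [7] identifies the order $\sqrt k$ as the limit of breadth-first-search methods (see Section 6). Whether $c_k=O(\sqrt k)$ can be attained has remained open.

For the bipartite problem, put
$$\mu_k(m,n)=\begin{cases}(mn)^{\frac12+\frac1{2k}}&k\text{ odd},\\ m^{\frac12+\frac1k}\,n^{\frac12}&k\text{ even}.\end{cases}$$
Naor and Verstraëte [10] proved that
$$\mathrm{ex}(m,n,C_{2k})\le(2k-3)\big(\mu_k(m,n)+m+n\big).\tag{1}$$
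This is usually stated for $m\le n$, and the other case follows by exchanging the classes. For $C_6$, Füredi, Naor and Verstraëte [5] obtained a bipartite bound that is asymptotically tight when $n=2m$. To our knowledge, no such sharp result with a superlinear number of edges was known for a single longer even cycle.

### New results

Throughout, $k\ge4$ is fixed, and implicit constants depend only on $k$.

**Theorem 1.** As $n\to\infty$,
$$\mathrm{ex}(n,C_{2k})\le\left(\tfrac12(k-1)^{\frac{k-1}{2k}}+o(1)\right)n^{1+1/k}.$$

The constant is less than $\sqrt k/2$. For large $n$ we get $\mathrm{ex}(n,C_8)<0.755\,n^{5/4}$ and $\mathrm{ex}(n,C_{10})<0.871\,n^{6/5}$. The previous constants were $3$ and $4$.

**Theorem 2.** For every $\varepsilon>0$ there is $C=C(k,\varepsilon)$ such that, for all $m,n\ge1$,
$$\mathrm{ex}(m,n,C_{2k})\le(1+\varepsilon)(k-1)^{\lfloor k/2\rfloor/k}\,\mu_k(m,n)+C(m+n).$$

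The leading constant in Theorem 2 is best possible for $k=5$ and $k=7$.

**Theorem 3.**

(a) As $n\to\infty$, we have $\mathrm{ex}(n,4n,C_{10})=(4+o(1))n^{6/5}$.

(b) Let $q\to\infty$ through odd powers of $2$, and put $m=(1+q)(1+q^3)(1+q^6)$ and $n=(1+q^2)(1+q^3)(1+q^6)$. Then $\mathrm{ex}(m,6n,C_{14})=(6+o(1))q^{12}$.

We do not address whether $n^{1+1/k}$ is the correct order of $\mathrm{ex}(n,C_{2k})$ for every $k$.

### Method

Fix a root $r$ in a graph $G$, and let $L_i$ be the set of vertices at distance $i$ from $r$. The *parents* of a vertex of $L_i$ are all of its neighbours in $L_{i-1}$. Our upper bounds follow from one structural theorem, which needs no assumption on degrees.

**Theorem 4.** Let $G$ be a $C_{2k}$-free graph with root $r$. There are sets $S_i\subseteq L_i$ for $1\le i\le k$, with $|S_i|\le64k^5|L_{i-1}|$, such that every $z\in L_i\setminus S_i$ satisfies the following.

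(a) The vertex $z$ has at most $k-1$ parents.

(b) If $i\ge2$, there are at most $k-1$ paths $xyz$ with $x\in L_{i-2}$ and $y\in L_{i-1}\setminus S_{i-1}$.

The method of closing a path into a cycle through a breadth-first-search tree goes back to [2, 13]. The idea of examining three layers at once is due to Bukh and Jiang [3]. These arguments find the required path inside a long cycle with a chord.

In their work on cycle lengths in graphs of given chromatic number, Gao, Huo and Ma showed that a third neighbour can do the job of the chord.

**Lemma 5** ([6, Lemma 3.2]). Let $F$ be a connected graph of minimum degree at least three, and let $(A,B)$ be a partition of $V(F)$ into nonempty sets. For any cycle $C$ in $F$, there are paths with one end in $A$ and the other in $B$ of every length $1,\dots,|V(C)|-1$, unless $F$ is bipartite with bipartition $(A,B)$.

In Section 2 we use this lemma to control vertices with at least three parents. In Section 3 we extend the third-neighbour idea to graphs whose edges stand for longer paths. Section 4 proves Theorem 4, Section 5 deduces Theorems 1 and 2, and Section 6 proves Theorem 3.

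Besides Lemma 5, inequality (1) and the Bondy–Simonovits theorem, the upper bounds use the Erdős–Gallai theorem [4]: an $N$-vertex graph with more than $(k-1)(N-1)/2$ edges has a cycle of length at least $k$.

## 2. Two layers

In Sections 2–4, $G$ is a $C_{2k}$-free graph with root $r$, and $T$ is a breadth-first-search tree rooted at $r$. The words *ancestor* and *descendant* refer to $T$, and each vertex is its own ancestor.

For distinct $x,x'\in L_j$, let $h(x,x')\in\{1,\dots,j\}$ be their distance in $T$ from their lowest common ancestor. The path in $T$ from $x$ to $x'$ has length $2h(x,x')$, and its interior lies in $L_0\cup\dots\cup L_{j-1}$. We write $G[L_j,L_{j+1}]$ for the bipartite graph of edges between these two layers.

**Lemma 6.** Let $0\le j\le k-1$, and let $F$ be a subgraph of $G[L_j]$ or of $G[L_j,L_{j+1}]$.

(a) If $F$ is bipartite with minimum degree at least three, then $F$ has no cycle of length at least $2k$.

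(b) We have $e(F)\le2k|V(F)|$.

*Proof.* The case $j=0$ is trivial, so let $j\ge1$.

(a) Suppose there is such a cycle. We may assume that $F$ is connected. Let $U\subseteq L_j$ be a colour class of $F$. The lowest common ancestor of $U$ lies in $L_{j-h}$ for some $1\le h\le j$, and at least two of its branches meet $U$. Let $A$ be the part of $U$ in one such branch, and let $B=V(F)\setminus A$.

Since $\emptyset\ne A\subsetneq U$, the partition $(A,B)$ is not the bipartition of $F$. Lemma 5 gives a path of length $2(k-h)$ from $A$ to $B$. Its length is even, so it ends in $U\setminus A$. The path in $T$ between its ends has length $2h$ and completes a $C_{2k}$, a contradiction.

(b) Otherwise $F$ has a bipartite subgraph of minimum degree at least $k$. In that subgraph, an end of a longest path and its farthest neighbour along the path determine a cycle of length at least $2k$. This contradicts (a). ∎

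Call a pair of vertices of $L_j$ *heavy* if they have at least $k$ common neighbours in $L_{j+1}$, and *light* otherwise. A vertex is *wild* if it has at least three parents and some two of its parents form a light pair. Otherwise it is *tame*.

**Lemma 7.** Let $0\le j\le k-1$. Every tame vertex of $L_{j+1}$ has at most $k-1$ parents, and $L_{j+1}$ contains at most $k^2|L_j|$ wild vertices.

*Proof.* If a tame vertex had $k$ parents, all pairs of them would be heavy. We could arrange these parents cyclically and greedily choose distinct common neighbours for consecutive pairs, obtaining a $C_{2k}$.

Suppose there are more than $k^2|L_j|$ wild vertices. For each, choose a light pair of parents and a third parent. Each pair is chosen at most $k-1$ times. So there is a set $Z$ of more than $k|L_j|$ wild vertices whose chosen pairs are distinct.

While some vertex of $L_j$ is among the three chosen parents of exactly one or two members of $Z$, delete those members from $Z$. Each vertex of $L_j$ triggers this at most once. At the end,
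$$|Z|>(k-2)|L_j|\ge(k-1)|L_j|/2.$$

Let $F$ be formed by the edges from the members of $Z$ to their three chosen parents. Then $F$ has minimum degree at least three. By the Erdős–Gallai theorem, the graph on $L_j$ formed by the chosen pairs of the members of $Z$ has a cycle of length at least $k$. This gives a cycle of length at least $2k$ in $F$, contradicting Lemma 6(a). ∎

## 3. An $A$–$B$ lemma for links

Fix $1\le j\le k-2$. For $t\ge1$, a *$t$-link* is a path of length $2t$ with both ends in $L_j$ and no vertex in $L_0\cup\dots\cup L_{j-1}$. A link is *clean* if its interior avoids $L_j$. Since $G$ is $C_{2k}$-free,
$$\text{no two vertices }x,x'\in L_j\text{ are joined by a }(k-h(x,x'))\text{-link.}\tag{2}$$

In the next lemma, the vertex $w$ in condition (II) plays the role of the third neighbour in Lemma 5.

**Lemma 8.** Let $s\in\{1,2\}$, and let $\Gamma$ be a simple graph on $L_j$. Suppose the ends of each edge $f$ of $\Gamma$ are joined by a clean $s$-link $P_f$, and that these links have pairwise disjoint interiors. Suppose also that each edge $uv$ of $\Gamma$ satisfies one of the following conditions.

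**(I)** For every $\ell\in\{2,\dots,k-1\}$, there is $t\le\ell$ with $t\equiv\ell\pmod{2s}$ such that $u$ and $v$ are joined by a $t$-link.

**(II)** There is $w\in L_j\setminus\{u,v\}$ with the following property. For every $\ell\in\{2,\dots,k-1\}$, there is $t\le\ell$ with $t\equiv\ell\pmod s$ such that $w$ is joined to each of $u$ and $v$ by a $t$-link.

Then $e(\Gamma)\le32k^2|L_j|$.

The links in (I) and (II) need not be clean, and no disjointness is required of them.

*Proof.* Suppose $e(\Gamma)>32k^2|L_j|$. For each edge $f$, we name its ends $u_f,v_f$ and define a vertex $w_f$. If (I) holds, name the ends arbitrarily and put $w_f=u_f$. Otherwise, take $w_f$ from (II) and name the ends so that $h(w_f,v_f)\ge h(w_f,u_f)$.

Put $h_f=h(w_f,v_f)$. In both cases $u_f,v_f,w_f$ have the same ancestor in $L_{j-h_f}$, while $w_f$ and $v_f$ have different ancestors in $L_{j-h_f+1}$. Choose $h$ such that $h_f=h$ for at least $e(\Gamma)/k$ edges. Put $\ell=k-h$, so that $2\le\ell\le k-1$.

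We take two independent random partitions of $L_j$. For the first, label each vertex of $L_{j-h+1}$ by $A$ or $B$, uniformly and independently, and give each vertex of $L_j$ the label of its ancestor. For the second, place each vertex of $L_j$ in $U$ or $V$, uniformly and independently. Keep an edge $f$ if
$$h_f=h,\qquad w_f\in A,\qquad v_f\in B,\qquad u_f\in U,\qquad v_f\in V.$$

An edge with $h_f=h$ is kept with probability $1/16$. So for some outcome more than $2k|L_j|$ edges are kept. These edges contain a nonempty subgraph $\Gamma'$ of minimum degree greater than $2k$. By construction:

- every edge of $\Gamma'$ joins $U$ to $V$;
- every vertex of $\Gamma'$ in $V$ belongs to $B$;
- adjacent vertices of $\Gamma'$ have the same ancestor in $L_{j-h}$.

Take an edge $f$ of $\Gamma'$. Let $t$ be given by its condition for our value of $\ell$, and put $q=(\ell-t)/s$. There is a $t$-link starting at $w_f$ that ends at $v_f$ if $q$ is even, and at $u_f$ if $q$ is odd. (Under (I), $q$ is even.)

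Extend this link $q$ times, each time by a path $P_g$, where $g$ is an edge of $\Gamma'$ at the current end $x$. This is always possible. The current path has fewer than $2k$ vertices, whereas there are more than $2k$ paths $P_g-x$, and these are pairwise vertex-disjoint.

We obtain an $\ell$-link from $w_f\in A$ to a vertex $x^*$ of $\Gamma'$ in $V$. Thus $x^*\in B$. The two ends have the same ancestor in $L_{j-h}$ and different ancestors in $L_{j-h+1}$. Hence $h(w_f,x^*)=h$, contradicting (2). ∎

## 4. Three layers

### Patterns

A *pattern* is a bipartite graph $F$ with classes $X,Y$ that has exactly $k$ edges, has no isolated vertices, and satisfies $b:=|Y|\le k-1$.

Two vertices of $X$ are *twins* if both have degree one and they have the same neighbour. This partitions $X$ into *twin classes*. A vertex of degree at least two forms a class by itself.

For distinct $x,x'\in X$, let $\Lambda(x,x')$ be the set consisting of

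- the number $1$, if $x$ and $x'$ have a common neighbour in $F$;
- the numbers $2,\dots,b$, if $x$ and $x'$ are not twins.

If $x,x'$ are not twins, there are distinct $y\in N_F(x)$ and $y'\in N_F(x')$. In particular, $b\ge2$ and $2\in\Lambda(x,x')$.

Let $F^*$ be obtained from $F$ by joining each pair of vertices of $Y$ by a new path of length two. For each $t\in\Lambda(x,x')$, the graph $F^*$ has an $x$–$x'$ path of length $2t$ whose interior avoids $X$. For $t=1$ this is clear. For $t\ge2$, enter $Y$ at $y$, visit $t$ vertices of $Y$ in total, and leave at $y'$.

**Lemma 9.** Every pattern has distinct vertices $x_1,\dots,x_p\in X$, with $2\le p\le k$, and numbers $t_i\in\Lambda(x_i,x_{i+1})$ such that $t_1+\dots+t_p=k$. Here $x_{p+1}=x_1$.

*Proof.* Let $c$ be the number of twin classes. No vertex of $X$ has degree $k$. So if $c=1$, then $X$ consists of $k$ twins, and we use all of them with every $t_i=1$. Assume from now on that $c\ge2$.

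Suppose first that $2c\le k$. We visit all the classes in a cyclic order. A class incident with $a$ edges can contribute any integer $g$ with $2\le g\le\max(2,a)$ to the sum, as follows.

- If it consists of $a$ vertices of degree one, list $g-1$ of them. Use $t=1$ between them and $t=2$ to pass to the next class.
- If it is a single vertex of degree $a\ge2$, use $t=g$ to pass to the next class. This is allowed because $g\le a\le b$.

The numbers $a$ sum to $k$. So every total from $2c$ to $k$ can be obtained.

Now suppose that $2c>k$. If $k$ is even, take $k/2\ge2$ vertices from different classes, with every $t_i=2$. If $k$ is odd, take $x_1,x_2$ with a common neighbour; they exist because $k>b$. Add $(k-3)/2\ge1$ vertices from different classes that contain neither $x_1$ nor $x_2$. This is possible since $c\ge(k+1)/2$. Put $t_1=1$ and every other $t_i=2$. ∎

### Cells

Fix $1\le j\le k-2$. A *cell* is a set $Y\subseteq L_{j+1}$ that is contained in the set of parents of some tame vertex of $L_{j+2}$ and sends at least $k$ edges to $L_j$. By Lemma 7, a cell has at most $k-1$ vertices.

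**Proposition 10.** Every family $\mathcal Y$ of pairwise disjoint cells satisfies $|\mathcal Y|\le64k^2(k-1)^2|L_j|$.

*Proof.* **Step 1: an auxiliary graph.** Start with $G[L_0\cup\dots\cup L_{j+1}]$. For each $Y\in\mathcal Y$ and each pair of vertices in $Y$, add a new vertex adjacent to exactly that pair. Call the resulting graph $G^*$. Its layers up to $L_{j+1}$ are those of $G$, and the new vertices form the next layer.

We claim that $G^*$ is $C_{2k}$-free. A $2k$-cycle in $G^*$ contains at most $k$ new vertices. It suffices to replace them by distinct common neighbours of their pairs in the layer $L_{j+2}$ of $G$.

Treat the light pairs first. A light pair inside a cell is the entire parent set of a tame vertex, so different light pairs receive different vertices. Then treat the heavy pairs greedily; each has at least $k$ candidates. This produces a $C_{2k}$ in $G$, and the claim follows. From now on, all links are taken in $G^*$.

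**Step 2: popular and rare offers.** Let $Y\in\mathcal Y$. Every vertex of $Y$ has a parent and $|Y|<k$, so we can choose exactly $k$ edges from $Y$ to $L_j$ that cover $Y$. They form a pattern $F_Y$ with classes $X_Y\subseteq L_j$ and $Y$. The graphs $F_Y^*$ are subgraphs of $G^*$, and they are pairwise disjoint outside $L_j$.

Say that $Y$ *offers* $(\{x,x'\},t)$ if $x,x'\in X_Y$ and $t\in\Lambda(x,x')$ in $F_Y$. In that case $F_Y^*$ contains a clean $t$-link between $x$ and $x'$. An offer is *popular* if at least $k$ cells of $\mathcal Y$ make it, and *rare* otherwise. Choosing different cells greedily gives the following fact.

> $(*)$ Any list of at most $k$ offers, at most one of which is rare, can be realized by clean links with pairwise disjoint interiors.

If all the offers of some cell were popular, then Lemma 9 and $(*)$ would give a $C_{2k}$ in $G^*$. So every cell makes a rare offer. Choose one rare offer $(\{u,v\},t)$ for each cell, taking $u,v$ to be twins in its pattern whenever this is possible.

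Since $1\le t\le k-1$, each pair $\{u,v\}$ is chosen by at most $(k-1)^2$ cells. Retain one cell for each chosen pair. It remains to show that there are at most $64k^2|L_j|$ chosen pairs.

**Step 3: applying Lemma 8.** Put a chosen pair $uv$ in the graph $\Gamma_1$ if $u,v$ have a common neighbour in the pattern of its retained cell. Otherwise put it in $\Gamma_2$. For an edge $uv$ of $\Gamma_s$ we have $s\in\Lambda(u,v)$. So the retained cells supply clean $s$-links for the edges of $\Gamma_s$, with pairwise disjoint interiors.

We check that every edge $uv$ satisfies (I) or (II). Let $F$ be its pattern, with classes $X,Y$ and $b=|Y|$.

*Case 1: $s=1$, and $u,v$ are not twins.* Then $\{1,2\}\subseteq\Lambda(u,v)$, so (I) holds.

*Case 2: $s=1$, and $u,v$ are twins.* Since $k>2$, there is $w\in X\setminus\{u,v\}$. The sets $\Lambda(w,u)$ and $\Lambda(w,v)$ are equal and contain $1$ or $2$. So (II) holds.

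*Case 3: $s=2$, and some $w\in X\setminus\{u,v\}$ is a twin of neither $u$ nor $v$.* If $b\ge3$, both $\Lambda(w,u)$ and $\Lambda(w,v)$ contain $\{2,3\}$. If $b=2$, then $u$ and $v$ have degree one and different neighbours. Hence $w$ is adjacent to both vertices of $Y$, and both sets contain $\{1,2\}$. Either way, (II) holds.

*Case 4: $s=2$, and every vertex of $X\setminus\{u,v\}$ is a twin of $u$ or of $v$.* Then $F$ is the disjoint union of two stars, so $k=|X|+b-2$. The chosen pair is not a pair of twins. By our rule for choosing offers, every offer that this cell makes for a pair of twins is therefore popular.

Given $2\le\ell\le k-1$, write $\ell=t+a$ with $2\le t\le b$ and $0\le a\le|X|-2$. List $a+2$ distinct vertices: first $u$, then zero or more twins of $u$, then zero or more twins of $v$, and finally $v$.

Exactly $a$ consecutive pairs in this list are twins. The one remaining consecutive pair is not a pair of twins, so it is offered with the value $t$. By $(*)$, we can join the twin pairs by clean $1$-links and the remaining pair by a clean $t$-link, all with disjoint interiors. Their union is an $\ell$-link from $u$ to $v$. So (I) holds.

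Lemma 8, applied in $G^*$, now gives $e(\Gamma_1)+e(\Gamma_2)\le64k^2|L_j|$. ∎

### Proof of Theorem 4

For $2\le i\le k-1$, choose a maximal family of pairwise disjoint cells in $L_i$. Let $S_i$ consist of the vertices of these cells and the wild vertices of $L_i$. For $i=1$ and $i=k$, let $S_i$ consist of the wild vertices only. By Lemma 7 and Proposition 10,
$$|S_i|\le\big(k^2+64k^2(k-1)^3\big)|L_{i-1}|\le64k^5|L_{i-1}|.$$

Let $z\in L_i\setminus S_i$. Then $z$ is tame, which gives (a). For $i=2$, (b) follows from (a) because $|L_0|=1$. For $i\ge3$, let $Y$ be the set of parents of $z$ outside $S_{i-1}$. If (b) failed, $Y$ would be a cell disjoint from all the chosen cells in $L_{i-1}$, contrary to maximality. ∎

## 5. Counting walks

Let $G$ be $C_{2k}$-free. For each possible root, fix sets $S_i$ as in Theorem 4. A walk $v_0v_1\dots v_p$ with $p\le k$ is *good* if $v_i\in L_i\setminus S_i$ for all $1\le i\le p$, where the layers and the sets $S_i$ are those of the root $v_0$. Otherwise the walk is *bad*.

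**Lemma 11.**

(a) For $p\le k$, there are at most $(k-1)^{\lfloor p/2\rfloor}$ good walks of length $p$ with a given first and last vertex.

(b) Let $\Delta_0,\dots,\Delta_{k-1}\ge\delta>0$. Suppose that, for each $i<k$, the last vertex of every walk of length $i$ from $r$ has degree at most $\Delta_i$. Then the number of bad walks of length $k$ from $r$ is $O(\Delta_0\cdots\Delta_{k-1}/\delta)$.

*Proof.* For (a), trace the walk backwards two steps at a time, using Theorem 4(b).

For (b), put $D_i=\Delta_0\cdots\Delta_{i-1}$, with $D_0=1$. Then $|L_i|\le D_i$. Consider the bad walks whose longest good initial segment is $v_0\dots v_i$, where $0\le i<k$. The step from $v_i$ to $v_{i+1}$ goes to a parent of $v_i$, stays in $L_i$, or enters $S_{i+1}$. By Theorem 4 and Lemma 6(b), the number of choices for $(v_i,v_{i+1})$ is at most
$$(k-1)|L_i|+4k|L_i|+2k\big(|L_i|+|S_{i+1}|\big)=O(D_i).$$
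There are $O(1)$ choices for the initial segment, by (a), and at most $D_k/D_{i+1}$ choices for the rest of the walk. This gives $O(D_k/\Delta_i)$ walks. Sum over $i$. ∎

We combine Lemma 11 with the standard entropy method for counting walks, which underlies the Moore bounds for irregular graphs [1, 8]. Write $H$ for Shannon entropy. If $Z_0,\dots,Z_k$ is a Markov chain, then
$$H(Z_0,\dots,Z_k)=\sum_{i=1}^kH(Z_{i-1},Z_i)-\sum_{i=1}^{k-1}H(Z_i).\tag{3}$$

### Proof of Theorem 1

Let $G$ be a $C_{2k}$-free graph on $n$ vertices. Put $d=n^{1/k}$ and $K=d^{1/(2k)}$.

**Removing large degrees.** By the Bondy–Simonovits theorem, $e(G)=O(nd)$. So the set $R$ of vertices of degree greater than $Kd$ has size $O(n/K)$. Split $V(G)$ into $\lceil K\rceil$ parts of size $O(n/K)$. Every edge meeting $R$ lies inside the union of $R$ and one part. By the same theorem, the number of these edges is
$$O\big(K(n/K)^{1+1/k}\big)=o(nd).$$
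Delete them, and let $e$ be the number of remaining edges. The maximum degree is now at most $Kd$. We may assume that $2e\ge nd$, since otherwise the theorem holds.

**A random walk is usually good.** Let $Z_0,\dots,Z_k$ be the stationary simple random walk on the remaining graph. Each $(Z_{i-1},Z_i)$ is uniform on the $2e$ ordered adjacent pairs.

For each $i$, the probability that $Z_i$ has degree less than $d/K$ is at most $n(d/K)/(2e)\le1/K$. Any particular walk that avoids such vertices has probability at most $(nd)^{-1}(K/d)^{k-1}$. By Lemma 11(b), there are $O(n(Kd)^{k-1})$ bad walks of length $k$. So the probability $\rho$ that the random walk is bad satisfies
$$\rho=O\big(1/K+K^{2k-2}/d\big)=O(1/K).$$
In particular, $\rho\log n=o(1)$.

**Entropy.** For $2\le i\le k$, put $\beta_i=H(Z_{i-1}\mid Z_0,Z_i)$. The chain rule and the Markov property give
$$H(Z_1,\dots,Z_{k-1}\mid Z_0,Z_k)=\sum_{i=2}^k\beta_i$$
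and
$$H(Z_{i-2},Z_{i-1}\mid Z_0,Z_i)=\beta_{i-1}+\beta_i\qquad(3\le i\le k).$$

Given $Z_0$, $Z_i$ and the event that the walk is good, the pair $(Z_{i-2},Z_{i-1})$ takes at most $k-1$ values, by Theorem 4(b). The indicator of this event has entropy $o(1)$. Hence, for $3\le i\le k$,
$$\beta_{i-1}+\beta_i\le\log(k-1)+2\rho\log n+o(1)=\log(k-1)+o(1).\tag{4}$$

By the Markov property and stationarity,
$$\beta_3\ge H(Z_2\mid Z_0,Z_1,Z_3)=H(Z_2\mid Z_1,Z_3)=\beta_2.$$
So (4) also gives $\beta_2\le\frac12\log(k-1)+o(1)$. Group $\beta_2,\dots,\beta_k$ into consecutive pairs, leaving $\beta_2$ alone if $k$ is even. In both cases,
$$\sum_{i=2}^k\beta_i\le\frac{k-1}2\log(k-1)+o(1).$$

Finally, (3) and $H(Z_0,Z_k)\le2\log n$ give
$$k\log(2e)-(k-1)\log n\le H(Z_0,\dots,Z_k)\le2\log n+\frac{k-1}2\log(k-1)+o(1).$$
Thus $(2e)^k\le(1+o(1))(k-1)^{(k-1)/2}n^{k+1}$, as required. ∎

### Proof of Theorem 2

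Choose $K$ large in terms of $k$ and $\varepsilon$, and then choose $C$ large in terms of $k$, $\varepsilon$ and $K$. Suppose that $G$ is a $C_{2k}$-free bipartite graph with classes $M,N$ of sizes $m,n$, and that its number of edges $e$ exceeds the stated bound. In particular, $e>\mu_k(m,n)$ and $e>C(m+n)$.

Fewer than $m/K$ vertices of $M$ have degree greater than $Ke/m$. Fewer than $n/K$ vertices of $N$ have degree greater than $Ke/n$. Both exponents in $\mu_k$ are at least $1/2$. So by (1), the number of edges meeting these vertices is at most
$$4k\big(K^{-1/2}\mu_k(m,n)+m+n\big)\le\eta e,\qquad\text{where }\eta=4k\big(K^{-1/2}+C^{-1}\big).$$
Delete these edges to obtain a graph $G'$. Put
$$W=\frac{e^k}{m^{\lceil k/2\rceil-1}\,n^{\lfloor k/2\rfloor}}.$$

Start a simple random walk on $G'$ along a uniformly random edge directed from $M$ to $N$. Each step then traverses a uniformly random edge. By (3), the first $k$ steps have entropy at least $\log((1-\eta)^kW)$. So at least $(1-\eta)^kW$ walks of length $k$ in $G'$ start in $M$.

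Apply Lemma 11(b) in $G'$ to each root in $M$. Take $\Delta_i=Ke/m$ for even $i$, $\Delta_i=Ke/n$ for odd $i$, and $\delta=KC$. Since $m\Delta_0\cdots\Delta_{k-1}=K^kW$, only $O(K^{k-1}W/C)$ of these walks are bad. By the choice of $K$ and $C$, at least $(1+\varepsilon)^{-k}W$ are good.

There are at most $mn$ choices for the ends of such a walk if $k$ is odd, and at most $m^2$ if $k$ is even. In both cases, Lemma 11(a) yields
$$e^k\le(1+\varepsilon)^k(k-1)^{\lfloor k/2\rfloor}\mu_k(m,n)^k.$$
This contradicts the assumption on $e$. ∎

## 6. Sharpness

We use the blow-up construction of Lazebnik, Ustimenko and Woldar [9]. Take a bipartite graph of girth greater than $2k$, and replace every vertex in one class by $k-1$ copies with the same neighbourhood.

The resulting graph is $C_{2k}$-free. Indeed, by the girth assumption, a $2k$-cycle would project onto a tree. Each vertex of this tree in the uncopied class is visited only once, so it is a leaf. The tree is therefore a star, and the cycle would need $k$ copies of its centre.

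On the other hand, Theorem 2 gives
$$\mathrm{ex}(m,(k-1)n,C_{2k})\le(k-1+o(1))\,\mu_k(m,n)\qquad\text{whenever }\frac{\mu_k(m,n)}{m+n}\to\infty.\tag{5}$$

**Proof of Theorem 3.** For the generalized polygons used below, see [12].

(a) For every prime power $q$ there is a generalized hexagon of order $(q,q)$. Its incidence graph is $(q+1)$-regular, has girth $12$, and has $1+q+\dots+q^5$ vertices in each class. Take the largest prime $q$ for which this number is at most $n$. By the prime number theorem, $q=(1+o(1))n^{1/5}$. Blowing up one class by a factor of $4$ and adding isolated vertices gives the lower bound. The upper bound is (5) with $k=5$ and $m=n$.

(b) When $q$ is an odd power of $2$, there is a generalized octagon of order $(q,q^2)$. Its incidence graph has girth $16$, classes of the stated sizes $m$ and $n$, and $(1+q^2)m=(1+o(1))q^{12}$ edges. Blowing up the second class by a factor of $6$ gives the lower bound. Since $\mu_7(m,n)=(mn)^{4/7}=(1+o(1))q^{12}$, the upper bound is (5) with $k=7$. ∎

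**Remark.** The same construction explains the $\sqrt k$ barrier described in [7]. For a bipartite graph of girth greater than $2k$ with classes of sizes $N/(k-1)$ and $N$, the Moore bound [8] has leading term $\mu_k(N/(k-1),N)$. If this were attained, blowing up the smaller class would give $C_{2k}$-free graphs on $n=2N$ vertices with about $\gamma_k\sqrt k\,n^{1+1/k}$ edges, where $\gamma_k\to\frac12$ as $k\to\infty$. So any improvement of Theorem 1 by a fixed factor for all large $k$ would also improve the leading constant in the Moore bound for these graphs.
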